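\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\hF}{h_{\mathrm{Fal}}}

\begin{document}

\title[Heights of covers]{Heights and equations of covers with fixed branch locus in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Varieties are irreducible and defined over $\Qb$. Heights are absolute and logarithmic.

\subsection{Prologue: the height of an \'etale cover}

The Faltings height $\hF$ of a variety is the arithmetic degree of the space of holomorphic forms of top degree on a smooth projective model (see \ref{Sec:faltings}). For a curve it is the stable Faltings height of the Jacobian. We show that it grows at most quadratically in \'etale covers, whatever the dimension.

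\begin{theorem}\label{Th:faltings}
Let $U$ be a smooth variety of positive dimension. There is a constant $C$ such that every connected finite \'etale cover $U'\to U$, of degree $d$ and with monodromy group $G$, satisfies
$$|\hF(U')|\ \le\ C\,d\,\min\{d,\ 1+\log|G|\}.$$
\end{theorem}

Thus the height is $O(d^2)$ in general, and $O(d\log d)$ for Galois covers. The order $d\log|G|$ is attained by the modular curves $X_0(p)$, by Jorgenson and Kramer \cite{JK}.

The question goes back to Edixhoven, de Jong and Schepers \cite{EJS}. They bounded the geometric height of covers of a fibered complex surface, and conjectured a bound polynomial in $d$ for covers of a curve over a number field. Javanpeykar \cite{Ja} proved their conjecture. His bound for a Belyi cover of genus $g$ is $O(gd^5)$, and it rests on Green functions and intersection theory on arithmetic surfaces. We know of no earlier polynomial bound for covers of a general $U$ of dimension at least $2$.

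\subsection{The Riemann existence theorem}
Behind this question lies a more basic one. By the theorems of Riemann and Grauert--Remmert, a finite topological cover of the complement of a hypersurface $\Delta\subset\PP^n$ is algebraic, and it is defined over $\Qb$ if $\Delta$ is. How large must its equation be?

For $n=1$, Bilu and Strambi \cite{BS} found a plane model whose height is bounded linearly in the height of $\Delta$, but exponentially in the degree of the cover. The bounds of \cite{Ja} on Arakelov invariants are polynomial in the degree, but for more than three branch points they pass through a Belyi map and lose the linear dependence on the height of $\Delta$.

Theorem \ref{Th:equation} below gives, for every $n$, an equation whose height is at most quadratic in the degree of the cover, quadratic in the degree of $\Delta$, and linear in the height of $\Delta$. These exponents do not depend on $n$.

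\subsection{Cutting by lines}
Projection from a point fibers the cover in curves, as in de Jong's work on alterations \cite{dJ}. One could find an equation for each curve and interpolate, but the number of curves needed would grow with $d$. We record a function by its Taylor polynomials at the $d$ points over the center of projection instead. Whether given polynomials come from a global function can then be tested on a set of lines whose number is independent of $d$.

On each curve, the test is orthogonality to the holomorphic differentials. The height of this linear condition is bounded \emph{above} by means of Bost's \emph{lower} bound for the Faltings height. The inequality relating the two is an instance of Bost's slope method \cite{Bo}, and the $p$-adic estimate in it is a form of a theorem of Dwork and Robba \cite{DR}.

\subsection{The setup}
A \emph{place} $v$ is an embedding $\Qb\to\CC_p$, where $p\le\infty$ and $\CC_\infty=\CC$. Each of our local quantities depends only on the absolute value induced on some number field $L$, and $\sum_v$ stands for $[L:\QQ]^{-1}\sum_p\sum_{L\to\CC_p}$. For a vector, $|\cdot|_v$ is the maximum norm if $p<\infty$ and the Euclidean norm if $p=\infty$. The height of a non-zero vector is $\sum_v\log|\cdot|_v$. The height $h(E)$ of a subspace $E\subset\Qb^k$ is that of its Pl\"ucker vector. For a polynomial $F$ we put $h(F)=\sum_v\log\|F\|_v$, where $\|F\|_v$ is the maximum ($p<\infty$) or the sum ($p=\infty$) of the absolute values of the coefficients.

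Let $n\geq1$, and let $\Delta\subset\PP^n$ be defined by a squarefree form $F(x_0,\dots,x_n)$ of degree $\delta\ge1$. Let
$$\pi:X\to\PP^n$$
be a finite surjective morphism of degree $d$ from a normal variety, \'etale outside $\Delta$, with monodromy group $G$. Put
$$w=\log\gcd\big(|G|,\ \operatorname{lcm}(1,\dots,d)\big),\qquad \lambda=1+h(F)+2w.$$
Since $d$ divides $|G|$, Chebyshev's estimate gives
$$\log d\ \le\ w\ \le\ \min\{2d,\ \log|G|\}.$$
The letter $c$ denotes a constant depending only on $n$, which may change from line to line.

The coordinates are \emph{adapted} if $\Delta$ contains neither the point $O=(1:0:\dots:0)$ nor the hyperplane $H=\{x_0=0\}$. In that case we set $x_0=1$, scale $F$ so that $F(O)=1$, and write $P_1,\dots,P_d$ for the points over $O$. We abbreviate $dx=dx_1\wedge\dots\wedge dx_n$.

\subsection{The Faltings height}\label{Sec:faltings}
Let $Y$ be smooth and projective of dimension $n$, and let $\omega\in H^0(Y,\omega_Y)\otimes_v\CC_p$. For $p=\infty$ put $\|\omega\|_v^2=2^{-n}|\int_{Y_v}\omega\wedge\bar\omega|$. For $p<\infty$ we use the K\"ahler seminorm of Temkin \cite{Te}:
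$$\|\omega\|_v=\sup_{|\cdot|}\ \inf\Big\{\max_i|b_ia_{i1}\cdots a_{in}|\ :\ \omega=\sum_i b_i\,da_{i1}\wedge\dots\wedge da_{in}\Big\}.$$
Here $a_{ij},b_i$ lie in the function field $\CC_p(Y)$, and the supremum is over the absolute values of this field which extend that of $\CC_p$. The norm of an element of the determinant line is the infimum of $\prod\|\omega_i\|_v$ over its expressions as $\omega_1\wedge\dots\wedge\omega_{p_g}$. For any basis of $H^0(Y,\omega_Y)$ we set
$$\hF(Y)=-\sum_v\log\|\omega_1\wedge\dots\wedge\omega_{p_g}\|_v .$$
This is a birational invariant, so it makes sense for any variety.

Let us check that it is well defined. Each absolute value has a center on a proper integral model of $Y$. On each of finitely many affine charts, a non-zero constant multiple of $\omega$ has an expression with $a_{ij},b_i$ regular. Hence $\|\omega\|_v<\infty$. Positivity will follow from \eqref{Eq:cauchy}. If the model is smooth, the unit ball is exactly the lattice of forms regular on the model. Indeed, the absolute value attached to the special fiber satisfies $|\partial a/\partial z_i|\le|a|$ in \'etale coordinates $z_i$. So almost all terms of the sum vanish.

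The same argument applies to a regular semistable model of a curve whose special fiber has smooth components, because its dualizing sheaf is locally generated by a form $da$ or $da/a$. The sections of that sheaf are the N\'eron differentials of the Jacobian (see \cite{BLR}, 9.7). So for a curve $Y$ of genus $g$ we recover the stable Faltings height. Bost's lower bound (\cite{GR}, Appendix) reads
\begin{equation}\label{Eq:bost}
\hF(Y)\ \ge\ -\tfrac g2\log(2\pi^2)\ \ge\ -2g .
\end{equation}

\subsection{Main results: linear version}
Assume the coordinates are adapted. Put
$$m=4n\delta,\qquad N=m+1,\qquad B=\binom{m+n}{n}.$$
Let $V=H^0(X,\pi^*\cO(m))$, viewed as the space of regular functions on $\pi^{-1}(\bbA^n)$ with poles of order at most $m$ over $H$. Let
$$J:V\to\Qb^{dB}$$
send a function to the coefficients of degree $<N$ of its Taylor series at $P_1,\dots,P_d$.

\begin{theorem}\label{Th:jets}
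The map $J$ is injective, $\dim V\ge\frac34dB$, and
$$h(JV)\le c\,d\,\delta^{n+1}\lambda .$$
\end{theorem}

\subsection{Main results: equations}
The next statement holds in arbitrary coordinates.

\begin{theorem}\label{Th:equation}
The function field of $X$ is generated over $\Qb(x_1,\dots,x_n)$ by a root of a polynomial
$$\Phi=y^d+a_1(x)y^{d-1}+\dots+a_d(x),\qquad \deg a_i\le 4n\delta i,$$
in which the coefficients of $a_i$ are algebraic integers, all of whose conjugates have absolute value at most
$$\exp\big(c\,i\,\delta\,(h(F)+\delta+w)\big).$$
In particular $h(\Phi)\le c\,d\,\delta\,(h(F)+\delta+d)$.
\end{theorem}

For one more factor of $d$ we can keep the field of definition. The bound does not involve the degree or the discriminant of the field.

\begin{proposition}\label{Prop:rational}
Suppose that the coordinates are adapted and that $X$, $\pi$ and $P_1$ are defined over a number field $K$. Then $K(X)$ is generated over $K(x_1,\dots,x_n)$ by a root of a monic polynomial $\Phi\in K[x][y]$ with the degrees above and with $h(\Phi)\le c\,d^3\delta^{n+1}\lambda$.
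\end{proposition}

\section{Proofs}

We use the following facts on heights of subspaces. For the first two see \cite{BG}, Section 2.8. The third follows by taking exterior powers. The last is a weak form of Zhang's absolute Siegel lemma (\cite{Zh}, Theorem 5.2; \cite{DP}, Lemme 4.7).
\begin{enumerate}
\item[\bf H1.] We have $h(E)\geq 0$ and $h(E^\perp)=h(E)$. Coordinate subspaces have height $0$. If $E,E'$ involve disjoint sets of coordinates, then $h(E\oplus E')=h(E)+h(E')$.
\item[\bf H2.] We have $h(E\cap E')\le h(E)+h(E')$.
\item[\bf H3.] If a linear map $A$ is injective on $E$ and has norm at most $C_v$ on $E\otimes_v\CC_p$, then $h(AE)\le h(E)+\dim E\cdot\sum_v\log C_v$.
\item[\bf H4.] A subspace $E$ of dimension $r\ge1$ has a basis whose heights add up to at most $h(E)+r\log r+1$.
\end{enumerate}

\subsection{Proof of Theorem \ref{Th:jets}}
We begin with two local estimates. If $v$ lies over a prime $p$, let $\kappa_v$ be the largest power of $p$ which divides $|G|$ and is at most $d$. Put $\kappa_v=1$ if $v$ is archimedean. Define
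$$\rho_v=\kappa_v^{-2}\,\|F\|_v^{-1}\le1,\qquad\text{so that}\qquad\sum_v\log\rho_v^{-1}=\lambda-1 .$$

\begin{lemma}\label{Lem:split}
Over the open polydisc of radius $\rho_v$ about $O$, the cover $\pi$ is a disjoint union of $d$ analytic sections.
\end{lemma}

{\em Proof.} Since $F(O)=1$, the polynomial $F$ has no zero in the open polydisc of radius $\|F\|_v^{-1}$. This settles the archimedean case. Let $v$ be finite and write $\kappa=\kappa_v$.

Take $u\in\CC_p^n$ with $0<|u|_v<\|F\|_v^{-1}$, and pull back $\pi$ along $s\mapsto su$. We get an affinoid curve $A$, finite \'etale over the closed unit disc. Its canonical reduction is a reduced curve, finite over $\bbA^1$. Formal fibers at smooth points are open discs (\cite{BL}, Proposition 2.2). So the preimage of all but finitely many residue discs is a disjoint union of open unit discs.

Let $Q$ lie in one of the latter discs, and choose a coordinate $z$ on it vanishing at $Q$. The cover is given there by $s-s(Q)=\sum_{i\ge1}b_iz^i$, with $|b_i|\le1$, and $|b_e|=1$ for $e$ the degree of this map of discs. The number $e$ is the size of an orbit of a subgroup of $G$ on the $d$ sheets, so $|e|\ge\kappa^{-1}$. The derivative has no zero in the disc, so $|b_1|\ge|ib_i|$ for all $i$. In particular $|b_1|\ge\kappa^{-1}$.

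If $\kappa=1$, the map is an isomorphism. Otherwise $\kappa\ge p$, and for $0<|z|<1/p$ the linear term strictly dominates the others, because $|i|\ge p^{1-i}$. In both cases the map has an inverse through $Q$ on the open disc of radius $\kappa^{-2}$ about $s(Q)$. For $y\in\cO(A)$, Cauchy's inequality gives
$$\Big|\frac1{k!}\frac{d^ky}{ds^k}(Q)\Big|\le\kappa^{2k}\sup_A|y| .$$
As $A$ is \'etale over the disc, $d^ky/ds^k$ lies in $\cO(A)$. Its maximum is attained away from any given finite set of residue discs. So the inequality holds at \emph{every} point of $A$, including those over $s=0$.

Let $y$ be regular on $\pi^{-1}(\bbA^n)$. It is bounded over the closed unit polydisc. Letting $u$ vary, we bound the homogeneous parts of its Taylor series at $P_j$, and find that the series converges on the open polydisc of radius $\rho_v$. So each $P_j$ extends to a section. Distinct sections of an \'etale cover of a connected space are disjoint. \qed

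\begin{lemma}\label{Lem:forms}
Let $X'\to\PP^n$ be a finite cover by a normal variety which, for every $v$, splits over the open polydisc of radius $r_v\le1$ about $O$. Suppose that the map sending a holomorphic form $f\,dx$, on a resolution of $X'$, to the Taylor coefficients of $f$ of degree $<M$ at the points over $O$ is injective. Then its image $I$ satisfies
$$h(I)+\hF(X')\le p_g(X')\Big((M+n-1)\sum_v\log r_v^{-1}+\frac n2\log M\Big).$$
\end{lemma}

{\em Proof.} Write $\omega=\sum_\alpha f_{j\alpha}x^\alpha\,dx$ on the $j$-th sheet. Let $v$ be finite and $r<r_v$. The Gauss norm of radius $r$ on this sheet is an absolute value of $\CC_p(X')$ satisfying $|\partial a/\partial x_i|\le|a|/r$. The definition of $\|\omega\|_v$ therefore gives
\begin{equation}\label{Eq:cauchy}
|f_{j\alpha}|\,r_v^{|\alpha|+n}\le\|\omega\|_v .
\end{equation}
For archimedean $v$, integration over the sheets gives
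$$\sum_{j,\alpha}\frac{|f_{j\alpha}|^2\,r_v^{2|\alpha|+2n}}{\prod_i(\alpha_i+1)}\le\|\omega\|_v^2 .$$
So our map has norm at most $r_v^{-(M+n-1)}$, multiplied by $M^{n/2}$ if $v$ is archimedean. Take determinants and sum over $v$. \qed

\medskip
{\sc The curves.} For $u=(1,u_2,\dots,u_n)$, regarded as a point of $\bbA^{n-1}$, let $\ell_u$ be the projective line $x=su$. Let $T\subset\bbA^{n-1}$ be the set of $u$ for which $\ell_u$ meets $\Delta$ in $\delta$ distinct points, none of them on $H$. It is open and dense. By Abhyankar's lemma, $\pi$ is locally obtained by extracting a root of $F$ over a smooth point of $\Delta$. So the curves $C_u=\pi^{-1}(\ell_u)$ form a smooth family over $T$. They are connected by Zariski's theorem on transversal lines.

A function $y\in V$ with $Jy=0$ restricts on $C_u$ to a section of a bundle of degree $md$ with $Nd$ zeros. So it vanishes on every $C_u$, and $J$ is injective. For the same reason $H^0(C_u,\cO(m))$ injects into $(\Qb[s]/s^N)^d$. Call the image $V_u$.

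\begin{lemma}\label{Lem:curve}
If the coordinates of $u\in T$ are roots of unity, then $h(V_u)\le c\,d\,\delta^2\lambda$.
\end{lemma}

{\em Proof.} Let $C'\to\PP^1$ be the pullback of $C_u\to\ell_u$ along $s=t^2$. Since $C_u$ is unramified over $0$ and $\infty$, the curve $C'$ is smooth and connected. Its genus $g'$ is at most $\delta d$, by the Riemann--Hurwitz formula. By Lemma \ref{Lem:split} it splits over $|t|<\rho_v^{1/2}$.

Since $2Nd>2g'-2$, Lemma \ref{Lem:forms} applies to $C'$ with $M=2N$. Together with \eqref{Eq:bost} it gives
$$h(I)\le g'\big(2+N\lambda+\tfrac12\log 2N\big)\le c\,d\,\delta^2\lambda .$$

Let $V'\subset(\Qb[t]/t^{2N})^d$ be the image of $H^0(C',\cO(2N))$. A tuple $a$ lies in $V'$ exactly when $t^{-2N}a$ is the principal part of a function on $C'$ regular away from $t=0$. By Serre duality, this happens exactly when the residues of $t^{-2N}a\,\omega$ add up to zero for all holomorphic $\omega$. So $V'=I^\perp$ up to a permutation of coordinates, and $h(V')=h(I)$.

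The function $t$ has simple poles, and $C'\to C_u$ is ramified at them. Decomposing under $t\mapsto -t$, we get
$$H^0(C',\cO(2N))=H^0(C_u,\cO(N))\ \oplus\ t\,H^0(C_u,\cO(N-1)).$$
The first summand involves only even powers of $t$ and the second only odd ones. As $N-1=m$, (H1) gives $h(V_u)\le h(V')$. \qed

\medskip
{\sc Testing on a grid.} Tuples of roots of unity are Zariski dense. So we can choose sets $S_2,\dots,S_n$, each consisting of $N$ roots of unity, such that $S=S_2\times\dots\times S_n$ lies in $T$. (For $n=1$, both $S$ and $T$ are a point.)

Call a subset $A\subset T$ \emph{saturated} if it contains $L\cap T$ whenever $L$ is a line parallel to a coordinate axis containing $N$ points of $A$. We observe:
\begin{quote}
$(*)$ A saturated set which contains $S$ contains a dense open subset of $T$.
\end{quote}
Indeed, suppose that $\Omega\times S_k\times\dots\times S_n\subset A$, where $\Omega$ is non-empty and open in $\bbA^{k-2}$. Let $\Omega'$ be the set of $u'\in\Omega\times\bbA^1$ with $\{u'\}\times S_{k+1}\times\dots\times S_n\subset T$. It is non-empty and open, and $\Omega'\times S_{k+1}\times\dots\times S_n\subset A$ by saturation. Now induct on $k$.

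View an element of $\Qb^{dB}$ as a $d$-tuple of polynomials of degree $<N$. Let $R_u:\Qb^{dB}\to(\Qb[s]/s^N)^d$ be the substitution $x=su$.

\begin{lemma}\label{Lem:grid}
We have $JV=\bigcap_{u\in S}R_u^{-1}(V_u)$.
\end{lemma}

{\em Proof.} One inclusion is clear. Let $a$ belong to the right hand side, and put $A=\{u\in T: R_ua\in V_u\}$.

We first show that $A$ is saturated. Let $L$ be a line containing $N$ points of $A$. The lines $\ell_u$ with $u\in L$ span a plane $\Pi$. Let $\Sigma$ be the normalization of $\Pi$ in the restriction of the cover to $\Pi\setminus\Delta$. The preimage $D\subset\Sigma$ of our $N$ lines is a reduced divisor in $|\cO_\Sigma(N)|$. It is the union of $N$ curves $C_u$, which meet only at the points $P_j$.

On each of these curves we have a section of $\cO(m)$ which agrees with $a$ modulo $s^N$. A binary form of degree at least $N-1$ can take arbitrary values at $N$ pairwise non-proportional vectors. So the completed local ring of $D$ at $P_j$ contains every tuple of series, one on each branch, which are divisible by $s^N$. Hence our sections glue to a section of $\cO_D(m)$.

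By Mumford's vanishing theorem \cite{Mu}, the inverse of an ample line bundle on a normal projective surface in characteristic $0$ has no $H^1$. Thus $H^1(\Sigma,\cO(m-N))=0$, and the section extends to $\Sigma$. Its Taylor polynomials of degree $<N$ agree with $a$ on $N$ lines through $O$, hence on $\Pi$. Restricting it to the other curves gives $L\cap T\subset A$.

By $(*)$, the set $A$ contains a dense open set. Over a smaller open set the $V_u$ form a subbundle, of which $u\mapsto R_ua$ is a section. This gives a rational function $y$ on $X$ whose restriction to a general $C_u$ is the section of $\cO(m)$ with Taylor polynomials $R_ua$. The poles of $y$ over $\bbA^n$ lie over a cone with vertex $O$. Let $Q(x_1,\dots,x_n)$ be a non-zero form of least degree $e$ such that $z=Qy$ is a global section of $\pi^*\cO(m+e)$. Comparing on general lines, we see that the Taylor series of $z$ agree with $Qa$ in degrees $<N+e$.

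Suppose that $Q$ has an irreducible factor $Q_1$, and let $\ell$ be a line through $O$ in the cone $Q_1=0$. By going-down, each irreducible component of $\pi^{-1}(\ell)$ dominates $\ell$, say with degree $k$. On this component $z$ is a section of a bundle of degree $k(m+e)$, with at least $k(N+e)$ zeros over $O$. So $z$ vanishes on the whole preimage of the cone. The cone contains $O$, so $\pi$ is \'etale over its generic point. Hence $z/Q_1$ is regular, contrary to the choice of $Q$. Therefore $e=0$, $y\in V$ and $Jy=a$. \qed

\medskip
{\sc The height.} For $u\in S$ the transpose of $R_u$ is injective. Its norm is $1$ at finite places and at most $N^{n/2}$ at the others. By (H1) and (H3), every subspace $E$ of $(\Qb[s]/s^N)^d$ satisfies
\begin{equation}\label{Eq:pullback}
h(R_u^{-1}E)=h(R_u^{\,\mathrm t}E^\perp)\le h(E)+\tfrac n2\,dN\log N .
\end{equation}
Since $|S|=N^{n-1}$, Lemmas \ref{Lem:curve} and \ref{Lem:grid} and (H2) give $h(JV)\le c\,d\,\delta^{n+1}\lambda$.

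\medskip
{\sc The dimension.} Let $f:Y\to\PP^n$ be the composite of $\pi$ with a resolution of $X$. By Koll\'ar's vanishing theorem \cite{Ko}, $H^i(\PP^n,f_*\omega_Y(j))=0$ for $i,j>0$. So the sheaf $f_*\omega_Y(n+1)$, of rank $d$, is $0$-regular and hence globally generated.

Write a section of this sheaf as $(y/F)\,dx$. The form $dx/F$ has simple poles along the components of $\pi^{-1}(\Delta)$, and order $\delta-n-1$ over $H$. Hence $y\in H^0(X,\pi^*\cO(\delta))$. This space therefore contains $d$ elements linearly independent over $\Qb(x)$. Multiplying them by the polynomials of degree at most $m-\delta$, we get
$$\dim V\ge dB\prod_{i=1}^n\Big(1-\frac\delta{m+i}\Big)\ge dB\Big(1-\frac{n\delta}m\Big)=\frac34dB .$$
This proves the theorem. \qed

\subsection{Proof of Theorem \ref{Th:equation}}
We may make the coordinates adapted by replacing $x_i$ with $x_i-\zeta_ix_0$ for $i\geq1$, and then $x_0$ with $x_0+\zeta x_1$, for suitable roots of unity $\zeta_i,\zeta$. These substitutions and their inverses preserve integrality. They multiply the archimedean norms of a form of degree $k$ by at most $c^k$, and so change $h(F)$ by at most $c\delta$. It is therefore enough to obtain the bound $\exp(c\,i\,\delta\lambda)$ in adapted coordinates.

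For $y\in V\otimes_v\CC_p$, let $M_v(y)$ be the supremum of $|y|$ over the preimage of the closed unit polydisc. The next lemma shows that Taylor polynomials control it, because $N>m$.

\begin{lemma}\label{Lem:sup}
We have $|y|\le M_v(y)\max\{1,|x_1|,\dots,|x_n|\}^m$ on $\pi^{-1}(\bbA^n)$, and
$$M_v(y)\le \epsilon_v\,\rho_v^{-m}\,|Jy|_v ,$$
where $\epsilon_v=1$ for finite $v$ and $\epsilon_v=2\cdot3^m\sqrt B$ for archimedean $v$.
\end{lemma}

{\em Proof.} Let $M(r)$ be the supremum of $|y|$ over the closed polydisc of radius $r\in|\CC_p^\times|$. The $i$-th coefficient of the characteristic polynomial of $y^k$ is a polynomial in $x$ of degree at most $ikm$. Comparing roots with coefficients gives $M(R)^k\le 2d\,(R/r)^{km}M(r)^k$ for $r\le R$. Letting $k\to\infty$, we get
$$M(R)\le(R/r)^mM(r).$$
This contains the first assertion.

Now let $r=\theta R$ with $\theta<1$ and $R<\rho_v$. On each sheet of Lemma \ref{Lem:split}, the homogeneous part of degree $k$ of $y$ is bounded on the polydisc of radius $r$ by
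$$\theta^kM(R)\le\theta^{k-m}M(r).$$
If $v$ is finite, this gives $M(r)\le\max\{|Jy|_v,\ \theta M(r)\}$, so $M(r)\le|Jy|_v$. If $v$ is archimedean, take $\theta=1/3$. The parts of degree $k>m$ then contribute at most $M(r)/2$, so $M(r)\le2\sqrt B\,|Jy|_v$. Finally use $M(1)\le r^{-m}M(r)$, and let $r$ tend to $\rho_v$ or $\rho_v/3$ respectively. \qed

\medskip
{\sc Many small functions.} Let $r=\dim V$, so that $\frac34dB\le r\le dB$. By Theorem \ref{Th:jets} and (H4), and since $\log d\le\lambda$, there is a basis $y_1,\dots,y_r$ with
$$\sum_i h(Jy_i)\le c\,d\,\delta^{n+1}\lambda .$$
Order it by increasing height and put $k=\lfloor dB/2\rfloor+1$. Heights are non-negative, $r-k+1\ge dB/4$, and $B\ge\delta^n$. Hence
$$h(Jy_i)\le c\,\delta\lambda\qquad\text{for } i\le k .$$

{\sc Scaling.} Suppose that $b_v>0$, that $b_v=1$ for almost all $p$, and that $\sum_v\log b_v>0$. Then some $\alpha\in\Qb^\times$ satisfies $|\alpha|_v\le b_v$ for all $v$. To see this, apply Minkowski's theorem in a fixed number field to the bounds $b_v^j$ with $j$ large, and take a $j$-th root. So we may rescale $y_1,\dots,y_k$ to achieve
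$$|Jy_i|_v\le\rho_v^m\quad(v\text{ finite}),\qquad |Jy_i|_v\le\rho_v^m\exp(c\,\delta\lambda)\quad(v\text{ archimedean}).$$

{\sc A generator.} A proper subfield of $\Qb(X)$ containing $\Qb(x)$ has degree at most $d/2$ over $\Qb(x)$. Its elements have the same Taylor series at points $P_j$ lying over the same point of the intermediate cover. As $J$ is injective, the subfield meets $V$ in a space of dimension at most $dB/2<k$. There are finitely many such subfields. So $y=\sum_{i\le k}\zeta_iy_i$ lies in none of them, for suitable roots of unity $\zeta_i$.

Let $\Phi$ be the minimal polynomial of $y$. Then $\deg a_i\le im$. By Lemma \ref{Lem:sup}, $M_v(y)\le1$ for finite $v$ and $M_v(y)\le\exp(c\,\delta\lambda)$ for archimedean $v$. Each coefficient of $a_i$ is bounded by the supremum of $|a_i|$ on the unit polydisc. This supremum is at most $1$ in the first case and at most $(d\,M_v(y))^i$ in the second. \qed

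\subsection{Proof of Proposition \ref{Prop:rational}}
Let $J_1y$ be the vector of Taylor coefficients of $y$ of degree at most $dm$ at the single point $P_1$. The map $J_1$ is defined over $K$. It is injective on $V$, because the curves $C_u$ are smooth and connected and $\cO(m)$ has degree $dm$ on them.

By Lemma \ref{Lem:split} and Cauchy's inequality, the entries of $J_1y$ are bounded by $\rho_v^{-dm}M_v(y)$. So by Lemma \ref{Lem:sup}, Theorem \ref{Th:jets} and (H3), the space $E=\{(Jy,J_1y):y\in V\}$ satisfies
$$h(E)\le h(JV)+dB\cdot c\,d\,\delta\lambda\le c\,d^2\delta^{n+1}\lambda .$$

Choose $r=\dim V$ entries of $J_1$ which are linearly independent on $V$. The dual basis $y_1,\dots,y_r$ is defined over $K$. Let $H_v\ge1$ be the norm of the exterior product of the vectors $(Jy_i,J_1y_i)$, so that $\sum_v\log H_v=h(E)$. The matrix formed by these vectors contains an identity block. So each of its entries is zero or, up to sign, a maximal minor, and is bounded by $H_v$.

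An element of $V$ generates the function field if its Taylor series at $P_1$ differs from those at $P_2,\dots,P_d$. This excludes $d-1$ subspaces, which are proper by the preceding proof. Hence some $y=\sum b_iy_i$ with integers $0\le b_i\le d$ is a generator. Lemma \ref{Lem:sup} gives
$$\sum_v\log\max\{1,M_v(y)\}\le h(E)+c\,\delta\lambda .$$
Bounding the coefficients of the minimal polynomial as before, we obtain $h(\Phi)\le c\,d^3\delta^{n+1}\lambda$. \qed

\subsection{Proof of Theorem \ref{Th:faltings}}
After shrinking $U$, we may write $U=Z\setminus D$, with $Z$ smooth and projective and $D$ a divisor with simple normal crossings. Fix a finite surjection $q:Z\to\PP^n$, a hypersurface $\Delta$ containing $q(D)$ and the branch locus of $q$, and adapted coordinates. From now on, constants $C$ and $C_v$ depend on these data but not on the cover.

Write $d_0$ and $G_0$ for the degree and monodromy group of $U'\to U$. Let $\psi:X\to Z$ be the normalization of $Z$ in $U'$, and put $\pi=q\psi$. If $k=\deg q$, then $d=kd_0$ and $|G|\le k!\,|G_0|^k$. So $\lambda\le C\min\{d_0,1+\log|G_0|\}$, and we must show that
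$$|\hF(X)|\le C\,d\,\lambda .$$

For a rational function $y$ put $\omega_y=(y/F)\,dx$. This form is regular in codimension one on $X$ exactly when $y$ is regular over $\bbA^n$, vanishes on $\pi^{-1}(\Delta)$, and has poles of order at most $\delta-n-1$ over $H$. Let $W\subset V$ be the space of such $y$. Every holomorphic form on a resolution of $X$ is $\omega_y$ for some $y\in W$.

\medskip
{\sc The upper bound.} We have $p_g\le\dim V\le dB$. Since $J$ is injective and $F(O)\ne0$, Lemma \ref{Lem:forms} applies with $M=N$ and $r_v=\rho_v$. As $h(I)\ge0$, it gives $\hF(X)\le c\,d\,\delta^{n+1}\lambda$.

\medskip
The lower bound needs two more lemmas.

\begin{lemma}\label{Lem:W}
We have $h(JW)\le C\,d\,\lambda$.
\end{lemma}

{\em Proof.} For $u\in S$, consider the sections $y$ of $\cO(m)$ on $C_u$ which vanish over $\Delta$ and have poles of order at most $\delta-n-1$ over $H$. Let $W_u\subset V_u$ be their image. The map $y\mapsto s^{n-1}y\,ds/F(su)$ identifies these sections with the holomorphic differentials on $C_u$ vanishing to order $n-1$ at every $P_j$.

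Let $I_u$ be the space given by Lemma \ref{Lem:forms} for $C_u$, with $M=N+n-1$. That lemma and \eqref{Eq:bost} give $h(I_u)\le C\,d\,\lambda$. We obtain $W_u$ from $I_u$ by intersecting with a coordinate subspace, dividing by $s^{n-1}$, and multiplying by $F(su)$ modulo $s^N$. So $h(W_u)\le C\,d\,\lambda$ by (H1)--(H3). In view of \eqref{Eq:pullback}, (H2) and Theorem \ref{Th:jets}, it remains to prove that
$$JW=JV\cap\bigcap_{u\in S}R_u^{-1}(W_u).$$

Let $D'$ be an irreducible component of $\pi^{-1}(\Delta\cup H)$, with its reduced structure. Projection from $O$ makes it finite over $\PP^{n-1}$ and \'etale over $T$. A section of $\cO_{D'}(j)$, with $j\le m$, which vanishes at all points over $S$ is zero. Indeed, on a curve in $D'$ of degree $e$ over a line, $N$ full fibers over $T$ supply $Ne>je$ zeros. So the set of $u\in T$ over which the section vanishes is saturated, and $(*)$ applies.

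Now let $y\in V$ satisfy $R_uJy\in W_u$ for all $u\in S$. By the previous paragraph $y$ vanishes on $\pi^{-1}(\Delta)$. Suppose that $y\neq0$ and that its largest pole order $j$ over $H$ exceeds $\delta-n-1$. Then $y$, regarded as a section of $\pi^*\cO(j)$, is non-zero on some component of $\pi^{-1}(H)$ and vanishes at its points over $S$. This is impossible, so $y\in W$. The other inclusion is clear. \qed

\begin{lemma}\label{Lem:norm}
For $y\in W\otimes_v\CC_p$ we have $\|\omega_y\|_v\le C_vM_v(y)$ if $v$ is finite, and $\|\omega_y\|_v\le C_v\,d^{(n+1)/2}M_v(y)$ if $v$ is archimedean. Moreover $C_v=1$ for almost all $p$.
\end{lemma}

{\em Proof.} Cover $Z$ by finitely many charts with \'etale coordinates $z_i$ in which $D=\{z_1\cdots z_l=0\}$. Put
$$\theta=\frac{dz_1\wedge\dots\wedge dz_n}{z_1\cdots z_l},\qquad\omega_y=g\,\theta,\qquad g=y\varphi .$$
Here $\varphi$ is a rational function on $Z$ independent of the cover. Over the chart, $\psi^*\theta$ has simple poles along $\psi^{-1}(D)$ and no other zeros or poles. So $g$ is regular over the chart and vanishes on $\psi^{-1}(D)$.

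Let $v$ be finite, and let $K$ be a number field over which our fixed data are defined. Choose a normal proper flat model of $Z$ over $\cO_K$. After blowing up in finitely many closed fibers and normalizing, we can cover it by finitely many affine open sets $\cU$ whose generic fibers lie in our charts. We rescale the $z_i$ to make them regular on $\cU$.

Let $C_v\geq1$ bound $|\varphi|\max\{1,|x_1|,\dots,|x_n|\}^m$ for the absolute values attached to the components of the fibers of the sets $\cU$ at $v$. We can take $C_v=1$ for almost all $p$. By continuity we may assume that $X$ and $y$ are defined over a finite extension $L$ of $K_v$. Let $\cU'$ be the normalization of $\cU\otimes\cO_{K_v}$ in $L(X)$. Its vertical prime divisors lie over those of $\cU$. The characteristic polynomial of $y$ shows that $|g|\le C_vM_v(y)$ at each of them.

Since $\cU'$ is normal and $g$ is regular on its generic fiber, the same bound holds for every absolute value with center in $\cU$. For such an absolute value $|z_i|\le1$. The expression $\omega_y=g\theta$ now gives the claim.

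Let $v$ be archimedean. By Lemma \ref{Lem:sup}, near each point of $Z(\CC)$ there is a non-zero holomorphic function $\sigma$, independent of the cover, with $|\sigma g|\le M_v(y)$. In suitable local coordinates $(t_1,t')$, the function $\sigma$ has no zero on a set $\{|t_1|=\eta,\ |t'|\le\eta'\}$. Apply the maximum principle on the preimages of the discs $t'=\mathrm{const}$. It gives $|g|\le C_vM_v(y)$ over a neighborhood of the point which does not depend on the cover.

So we can cover $Z(\CC)$ by the interiors of finitely many closed unit polydiscs, with coordinates adapted to $D$ as above, over which this bound holds. The ramification indices of $\psi$ are at most $d$, so $g^d/(z_1\cdots z_l)$ is holomorphic. The maximum principle gives
$$|g|\le C_vM_v(y)\,|z_1\cdots z_l|^{1/d}.$$
The integral of $|z|^{2/d-2}$ over the unit disc is a constant times $d$, and there are at most $d$ sheets. Hence $\|\omega_y\|_v^2\le C_v^2\,d^{n+1}M_v(y)^2$, after enlarging $C_v$. \qed

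\medskip
{\sc The lower bound.} By Lemma \ref{Lem:norm} each $\omega_y$ with $y\in W$ is square integrable, hence holomorphic on a resolution of $X$. So $y\mapsto\omega_y$ identifies $W$ with the space of holomorphic top forms.

By Lemmas \ref{Lem:sup} and \ref{Lem:norm}, and since $\log d\le\lambda$, we have $\|\omega_y\|_v\le A_v|Jy|_v$ with $\sum_v\log A_v\le C\lambda$. At every place, $JW\otimes_v\CC_p$ has an orthonormal basis. Taking determinants and using Lemma \ref{Lem:W}, we conclude that
$$-\hF(X)\ \le\ h(JW)+p_g\cdot C\lambda\ \le\ C\,d\,\lambda .$$
This completes the proof. \qed

\end{document}
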